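\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
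\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}

\title{Trapping Points and the Fatou Set \\ of a Self-Map of Berkovich
  Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that every endomorphism of projective space over a complete,
  algebraically closed, nontrivially valued nonarchimedean field has nonempty
  Fatou set. There is no hypothesis on the dimension, the characteristic or the
  reduction. Over $\CC_p$, some iterate maps a polydisk into itself. In
  dimension one, both statements come from a nonrepelling classical fixed
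  point. We show that such a point need not exist in dimension two, and we
  replace it with a fixed point theorem on the Berkovich space that holds for
  all unirational projective varieties.
\end{abstract}

\tableofcontents


\section{Introduction}

A holomorphic self-map of complex projective space can be chaotic everywhere,
as the Latt\`es examples show. Over a nonarchimedean field $K$, this never
happens in dimension one. Benedetto observed that the fixed-point index formula
and the ultrametric inequality force every rational function to have a
nonrepelling fixed point. Small disks about that point are mapped into
themselves, so the Fatou set is nonempty \cite{Ben01,Ben19}. Fixed points on
the Berkovich line carry further information \cite{Riv04}. Faber and Patra
recently described the whole fixed locus and bounded the number of its
components \cite{FP26a,FP26b}, and the index formula is again an essential
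constraint in their work.

Much less is known in higher dimension. Kawaguchi and Silverman defined the
Fatou set of an endomorphism of $\PP^N(K)$ and identified it with the locus
where a Green function is locally constant \cite{KS09}. Rodr\'iguez V\'azquez
studied its counterparts in the Berkovich space \cite{Rod16}. For a map with
good reduction the Fatou set is everything. More generally, Amerik's method
gives a periodic $p$-adic polydisk for a dominant rational map over a number
field, once finitely many primes $p$ are discarded \cite{Ame11}. At a bad
prime, however, the reduction may send the whole space into its own
indeterminacy locus. To our knowledge, it has not been decided whether an
endomorphism of $\PP^2(\CC_p)$ can have empty Fatou set.

We show that it cannot, in any dimension. The one-dimensional argument does not
carry over: there is a quadratic endomorphism of $\PP^2$ whose only classical
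fixed point lies in the Julia set (Example~\ref{ex:saddle_node}). The correct
substitute for a nonrepelling fixed point lives in the Berkovich space.


\subsection{Results}

Throughout, $K$ is a complete, algebraically closed, nontrivially valued
nonarchimedean field of any characteristic. Let $X \subset \PP^M$ be a
projective variety over $K$ of dimension $N \ge 1$, and let $f \colon X \to X$
be a surjective morphism. The main case is $X = \PP^N$, where every nonconstant
endomorphism is surjective. The \textbf{Fatou set} $\cF(f)$ is the largest open
subset of $X(K)$ on which the iterates of $f$ are equicontinuous for the
chordal metric. Its complement is the Julia set.

A \textbf{patch} for $f$ is a pair $(U,h)$. Here $U = \Spec A$ is the
complement in $X$ of a hyperplane that does not contain $X$, and $h \in A$ is a
nonzero function such that $f$ maps $\{h \ne 0\}$ into $U$. For points $x,y$ of
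the Berkovich space $U^\an$, we write
\[
  x \preceq y \quad \text{if} \quad |g(x)| \le |g(y)| \text{ for all } g \in A.
\]
Divisorial points, recalled in \S\ref{sec:notation}, generalize the type~II
points of the Berkovich line.

\begin{definition}
  \label{def:trapping}
  A divisorial point $\zeta \in X^\an$ is \textbf{trapping} for $f$ if there is
  a patch $(U,h)$ such that
  \begin{enumerate}
    \item $f(\zeta) \preceq \zeta$, and
    \item $|h(f^n(\zeta))| = 1$ for every $n \ge 0$.
  \end{enumerate}
\end{definition}

On the line, $h$ is a denominator for $f$. The first condition says that
$f(\zeta)$ lies in the closed disk bounded by $\zeta$. The second keeps the
orbit out of the residue classes of this disk that contain a pole, much like
the hole-avoiding condition of \cite{DM23}. Fixed points of type~II are
trapping, and so is the boundary point of a small closed disk about a
nonrepelling classical fixed point.

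Our first main result is a fixed point theorem.

\begin{theoremA}
  Every surjective endomorphism $f$ of a unirational projective variety has a
  trapping point $\zeta$. Its orbit satisfies $\zeta \succeq f(\zeta) \succeq
  f^2(\zeta) \succeq \cdots$ and converges to a fixed point of $f$.
\end{theoremA}

\begin{remark}
  Some hypothesis on $X$ is needed. Translation by $a$ on the Tate curve
  $K^\times/q^\ZZ$ has no Berkovich fixed point when $|a| \notin |q|^\ZZ$.
\end{remark}

We then show that a trapping point holds an open set of classical points
beneath it for all time. This gives the second main result.

\begin{theoremB}
  Every surjective endomorphism $f$ of a unirational projective variety $X$ has
  nonempty Fatou set. More precisely, there is a nonempty open subset of
  $\cF(f)$ whose forward orbit is bounded in the complement of a hyperplane. In
  particular, $f$ is not topologically transitive on $X(K)$.
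\end{theoremB}

When the residue field is uncountable, Fatou points on $\PP^N$ are easy to
find: each iterate rules out a proper closed set of residue classes, and a very
general class survives. The difficulty is with fields such as $\CC_p$, where
countably many hypersurfaces can use up every residue class.

On the line, nonemptiness of the Fatou set implies that the Julia set has no
interior. The same deduction applies in any dimension to the support of the
equilibrium measure.

\begin{corollary}
  \label{cor:support}
  Let $f$ be an endomorphism of $\PP^N$ of degree $d \ge 2$. The support of its
  equilibrium measure lies in the closure of $\cF(f)$ in $\PP^{N,\an}$ and is
  disjoint from $\cF(f)$. In particular, it meets $\PP^N(K)$ in a nowhere dense
  set.
\end{corollary}

Over the fields of arithmetic interest, we obtain a periodic polydisk. Write
$\cO$ for the valuation ring of $K$, and regard the unit polydisk $\cO^N$ as a
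subset of $\PP^N(K)$.

\begin{theoremC}
  Suppose that $K$ is the completed algebraic closure of a nonarchimedean local
  field, for example $K = \CC_p$. For every nonconstant endomorphism $f$ of
  $\PP^N$ over $K$, there are $n \ge 1$ and $\gamma \in \PGL_{N+1}(K)$ such
  that $\gamma \circ f^n \circ \gamma^{-1}$ maps $\cO^N$ into itself.
\end{theoremC}

The proofs have three steps. We first compose $f$ with a multivalued retraction
onto a skeleton and apply a Lefschetz theorem. The retraction can only increase
absolute values, so this yields a divisorial point with $f(\zeta) \preceq
\zeta$. A given skeleton controls only finitely many iterates, and the second
step is to see that $N$ iterates suffice: the orbit of $\zeta$ determines an
increasing chain of prime ideals in a ring of dimension at most $N$, and the
chain is constant after its first repetition. The last prime carries a dominant
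rational map over the residue field. In the third step we choose an orbit of
that map which avoids a bad locus, and we lift it to $K$.

Several of these ideas have antecedents. Retraction onto finite subtrees
underlies the fixed point theorems on trees used by Rivera-Letelier
\cite{Riv04} and by Favre and Jonsson \cite{FJ07}. Borisov and Sapir pass to
the stable image of a non-dominant polynomial map in \cite{BS05}. The use of
Hrushovski's theorem \cite{Hru04} to find orbits that avoid a subvariety is due
to Fakhruddin \cite{Fak03} and Amerik \cite{Ame11}.

We leave two questions open for $N \ge 2$. We do not know whether $\cF(f)$ is
always dense in $\PP^N(K)$. Nor do we know whether $f$ always has a classical
periodic point whose multipliers all have absolute value at most~1.

Section~\ref{sec:preliminaries} collects the results we need from analytic
geometry, topology and dynamics over the residue field.
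Section~\ref{sec:trapping} develops the algebra of trapping points. Theorems~A,
B and C are proved in Sections~\ref{sec:existence}, \ref{sec:classical}
and~\ref{sec:polydisks}, and the last of these ends with the example mentioned
above.


\subsection{Notation}
\label{sec:notation}

The maximal ideal of $\cO$ is $\mm$, and the residue field is $\tilde K$. Put
$\Gamma = \log|K^\times|$, a nonzero divisible subgroup of $\RR$. The norm of a
vector or matrix is the largest absolute value of its entries. Varieties are
integral. For a variety $X$ over $K$, the points of $X(K) \subset X^\an$ are
called \textbf{classical}. Our references for analytic geometry are
\cite{Ber90,BGR84}.

We write $\Val(X) \subset X^\an$ for the subspace of points that lie over the
generic point of $X$. These are the absolute values on $K(X)$ extending that of
$K$, with the topology of pointwise convergence. The space depends only on $L =
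K(X)$, so we also call it $\Val(L)$. A dominant map $Y \to X$ induces a
continuous map $\Val(Y) \to \Val(X)$. For $\zeta \in \Val(X)$, let $\tilde
K(\zeta)$ be the residue field of $K(X)$ with respect to $\zeta$. The point
$\zeta$ is \textbf{divisorial} if $\tilde K(\zeta)$ has transcendence degree
$\dim X$ over $\tilde K$. This property passes up and down finite extensions of
function fields.

For $u \in \RR^N$, the \textbf{monomial point} $\eta_u \in \Val(\Gm^N)$ is
given by
\begin{equation}
  \label{eq:monomial}
  \log \Big| \sum_{m \in \ZZ^N} c_m t^m \Big|_{\eta_u}
  = \max_m \big(\log|c_m| + \langle m,u \rangle\big).
\end{equation}
It is divisorial when $u \in \Gamma^N$.


\section{Preliminaries}
\label{sec:preliminaries}

The material in this section is known. We state the deeper results in the form
in which they will be used, and we prove the short lemmas.


\subsection{Divisorial points}

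Let $V$ be a reduced strictly affinoid space, with reduction map $V \to \tilde
V$. Each generic point of $\tilde V$ has a single preimage, with the same
residue field, and these preimages form the Shilov boundary of $V$
\cite[Prop.~2.4.4]{Ber90}. The preimage of a closed point is open and contains
a classical point. The preimage of a principal open subset of $\tilde V$ is an
affinoid domain whose reduction is that subset \cite[\S\S7.1.5, 7.2.6]{BGR84}.

\begin{lemma}
  \label{lem:affinoid}
  Let $\zeta$ be a divisorial point of a variety $U$ of dimension $N$. The
  value group of $\zeta$ is $|K^\times|$. There is a strictly affinoid domain
  $V$ in the smooth locus of $U^\an$ with Shilov boundary $\{\zeta\}$, and
  $\tilde V$ is an affine variety with function field $\tilde K(\zeta)$.
\end{lemma}

\begin{proof}
  Choose $t_1,\ldots,t_N \in K(U)$ of absolute value~1 at $\zeta$ with
  algebraically independent reductions. Then $\zeta$ restricts to the Gauss
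  norm on $K(t_1,\ldots,t_N)$, and $K(U)$ is finite over this field. Since
  $|K^\times|$ is divisible, the first assertion follows.

  Take a smooth affine open subset of $U$ on which the $t_i$ are regular. Bound
  a set of generators of its coordinate ring by a large element of
  $|K^\times|$, and impose $|t_i| \le 1$. This defines a strictly affinoid
  domain $V'$ containing $\zeta$. The reduction $\tilde V'$ has dimension $N$,
  and the image of $\zeta$ has residue field of transcendence degree $N$. So
  this image is a generic point of $\tilde V'$. Let $V$ be the preimage of an
  irreducible principal open neighborhood of it.
\end{proof}


\subsection{Skeleta}
\label{sec:skeleta}

A \textbf{standard scheme} is a finite product over $\cO$ of copies of $\Gm$
and of schemes
\[
  \Spec \cO[T_0,\ldots,T_k]/(T_0 \cdots T_k - a), \qquad 0 \ne a \in \mm.
\]
Its generic fiber is a torus. We call a flat $\cO$-scheme of finite type
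\textbf{polystable} if each point of its special fiber has an \'etale
neighborhood that is \'etale over a standard scheme. (This is usually called
nondegenerate polystable.) The following refinement of de Jong's alteration
theorem takes the place of resolution of singularities.

\begin{theorem}[Adiprasito--Liu--Pak--Temkin {\cite[\S1.3.2, \S5]{ALPT18}}]
  \label{thm:alteration}
  Let $\cX$ be an integral, flat, projective $\cO$-scheme. There is a proper,
  surjective, generically finite morphism $\cY \to \cX$ such that $\cY$ is
  integral and polystable, with smooth generic fiber.
\end{theorem}

For an affine $\cO$-scheme $\cU$ of finite type, let $\cU_\eta \subset
\cU_K^\an$ be the set of points at which all regular functions on $\cU$ have
absolute value at most~1.

\begin{theorem}[Berkovich]
  \label{thm:skeleton}
  Let $\cY$ be an integral, proper, polystable $\cO$-scheme whose generic fiber
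  $Y$ has dimension $N$. There are a compact polyhedron $S \subset \Val(Y)$ and
  a strong deformation retraction $(y,r) \mapsto y_r$ of $Y^\an$ onto $S$, with
  $0 \le r \le 1$. Writing $\tau(y) = y_1$, the following hold.
  \begin{enumerate}
    \item\label{item:point} If $\cY$ is smooth over $\cO$, then $S$ is a point.
    \item\label{item:order} If $g$ belongs to the local ring of $\cY$ at the
      reduction of $y$, then $g$ is defined at $y_r$ and $|g(y)| \le |g(y_r)|$
      for all $r$.
    \item\label{item:block} The space $Y^\an$ is covered by sets
      $\iota(\cU_\eta)$ of the following kind. The scheme $\cU$ is affine,
      $\iota \colon \cU \to \cY$ is \'etale, and there is an \'etale map $t
      \colon \cU \to \cT$ to a standard scheme with generic fiber $\Gm^N$. For
      each $y \in \cU_\eta$ there is a unique $z \in \cU_\eta$ with
      \[
        t(z) = \eta_u, \qquad u = (\log|t_1(y)|, \ldots, \log|t_N(y)|),
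      \]
      and this point satisfies $\tau(\iota(y)) = \iota(z)$.
  \end{enumerate}
\end{theorem}

See \cite[Thm.~5.2]{Ber99} and its proof for the retraction, and
\cite[\S5]{Ber04} for the polyhedral structure. The schemes $\cU$ in part~3 are
known as building blocks; see also \cite[\S2]{Vil19} and \cite[\S3.1]{Fen21}.
By part~2, the homotopy preserves $\Val(Y)$. Taking $\cY = \PP^N_\cO$, we see
that $\Val(\PP^N)$ is contractible.


\subsection{Multivalued maps}

An alteration has no single-valued inverse, so we will work with symmetric
products. Write $\Sym^m Z$ for the space of unordered $m$-tuples of points of a
space $Z$.

\begin{theorem}[Maxwell \cite{Max57}]
  \label{thm:maxwell}
  Let $S$ be a nonempty compact polyhedron, and let $\Psi \colon S \to \Sym^m
  S$ be a continuous map that is homotopic to a constant. Then some $s \in S$
  is an entry of $\Psi(s)$.
\end{theorem}

Indeed, Maxwell defines a homotopy invariant Lefschetz number for maps to a
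symmetric product, and he finds such a point $s$ whenever this number is
nonzero. A constant map has Lefschetz number $m$.

\begin{lemma}
  \label{lem:transfer}
  Let $L'/L$ be a finite extension of finitely generated fields over $K$. For
  some $m \ge 1$, there is a continuous map $\Val(L) \to \Sym^m \Val(L')$ that
  sends each $y$ to a tuple of extensions of $y$.
\end{lemma}

\begin{proof}
  Let $L''$ be a normal closure of $L'/L$, let $G = \Aut(L''/L)$, and put $m =
  \#G$. Let $Z$ be a projective model of $L$, and let $Z''$ be its
  normalization in $L''$. The map $(Z'')^\an \to Z^\an$ is a continuous
  surjection of compact Hausdorff spaces, and the preimage of $\Val(L)$ is
  $\Val(L'')$. So $\Val(L'') \to \Val(L)$ is a closed surjection, hence a
  quotient map. Its fibers are the $G$-orbits. The continuous map that sends $z
  \in \Val(L'')$ to the unordered tuple $\big((\sigma z)|_{L'}\big)_{\sigma \in
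    G}$ is $G$-invariant, so it descends to $\Val(L)$.
\end{proof}


\subsection{Orbits over the residue field}

Hrushovski proved the following \cite{Hru04}; a geometric proof is in
\cite[Thm.~0.1]{Var18}. Let $W$ be a variety over $\overline\FF_q$ that is
defined over $\FF_q$, and let $C \subset W \times W$ be a locally closed
subvariety that dominates both factors. Then $C$ meets the graph of the
$q^n$-Frobenius for all large $n$. We use the standard consequence below;
compare \cite{Fak03,Ame11}.

\begin{lemma}
  \label{lem:orbit}
  Let $\psi$ be a dominant rational self-map of a variety $W$ over an
  algebraically closed field $k$. Let $W_0 \subset W$ be a dense open set on
  which $\psi$ is regular. Then some point of $W_0(k)$ has its entire forward
  orbit in $W_0$.
\end{lemma}

\begin{proof}
  After shrinking $W$ and $W_0$, we may assume that both are smooth and affine
  and that $\psi \colon W_0 \to W$ is quasi-finite.

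  Suppose that $k = \overline\FF_p$, and choose a finite field over which $W$,
  $W_0$ and $\psi$ are defined. Hrushovski's theorem gives $w \in W_0(k)$ with
  $\psi(w) = \Phi(w)$, where $\Phi$ is a power of the Frobenius of that field.
  The map $\Phi$ preserves $W_0$ and commutes with $\psi$. Thus $\psi^n(w) =
  \Phi^n(w) \in W_0$ for all $n$.

  In general, spread out over a finitely generated subring $R \subset k$. After
  enlarging $R$, we get smooth $R$-schemes $\cW_0 \subset \cW$ with
  geometrically irreducible fibers and a quasi-finite morphism $\psi \colon
  \cW_0 \to \cW$. Choose a homomorphism $R \to \overline\FF_p$, and extend it
  to a valuation ring $R'$ of $k$ with residue field $\overline\FF_p$. The
  reduction of $\psi$ is quasi-finite, hence dominant, so it has an orbit in
  $\cW_0(\overline\FF_p)$. The ring $R'$ is henselian because $k$ is
  algebraically closed. Therefore the initial point of this orbit lifts to some
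  $w \in \cW_0(R')$. An $R'$-point of $\cW$ whose reduction lies in $\cW_0$ is
  a point of $\cW_0$. By induction, the orbit of $w$ stays in $\cW_0(R')
  \subset W_0(k)$.
\end{proof}


\section{Trapping lemmas}
\label{sec:trapping}

In this section $X$ is any projective variety of dimension $N$, the morphism $f
\colon X \to X$ is surjective, and $(U,h)$ is a patch with $U = \Spec A$. By
the definition of a patch, each $g \in A$ satisfies
\begin{equation}
  \label{eq:pullback}
  g \circ f = g'/h^e \quad \text{for some } g' \in A \text{ and } e \ge 0.
\end{equation}
The first of our three lemmas says that $f$ preserves the order on each level
set of $|h|$.

\begin{lemma}[First Trapping Lemma]
  \label{lem:first}
  Let $x,y \in U^\an$. If $x \preceq y$ and $|h(x)| = |h(y)| \ne 0$, then
  $f(x)$ and $f(y)$ lie in $U^\an$, and $f(x) \preceq f(y)$.
\end{lemma}

\begin{proof}
  Both images lie in $U^\an$ since $h$ does not vanish at $x$ or $y$. For $g
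  \in A$, equation \eqref{eq:pullback} gives
  \[
    |g(f(x))| = \frac{|g'(x)|}{|h(x)|^e} \le \frac{|g'(y)|}{|h(y)|^e}
    = |g(f(y))|. \qedhere
  \]
\end{proof}

Now let $\zeta$ be a divisorial point with $f(\zeta) \preceq \zeta$ and
$|h(\zeta)| = 1$. Its iterates $\zeta_n = f^n(\zeta)$ lie in $\Val(X) \subset
U^\an$. Define
\[
  A^\circ = \{g \in A : |g(\zeta)| \le 1\}.
\]
If $g \in A^\circ$, then the numerator $g'$ in \eqref{eq:pullback} also lies in
$A^\circ$, because $|g'(\zeta)| = |g(\zeta_1)| \le 1$. Whenever $\zeta_n
\preceq \zeta$, the set
\[
  \pp_n = \{g \in A^\circ : |g(\zeta_n)| < 1\}
\]
is a prime ideal of $A^\circ$. We do not need to know that $A^\circ$ is
finitely generated over $\cO$.

The second lemma reduces the infinitely many conditions in
Definition~\ref{def:trapping} to $N+1$ of them. It is important that this
number does not depend on $\zeta$.

\begin{lemma}[Second Trapping Lemma]
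  \label{lem:second}
  Let $\zeta$ be a divisorial point with $f(\zeta) \preceq \zeta$, and suppose
  that $|h(\zeta_n)| = 1$ for $0 \le n \le N$. Then $|h(\zeta_n)| = 1$ and
  $\zeta_{n+1} \preceq \zeta_n$ for every $n \ge 0$. In particular, $\zeta$ is
  trapping. Moreover, $\pp_n = \pp_N$ for every $n \ge N$.
\end{lemma}

\begin{proof}
  Suppose that $m \ge N$ and that $|h(\zeta_n)| = 1$ for $0 \le n \le m$.
  Repeated use of the First Trapping Lemma gives $\zeta_0 \succeq \zeta_1
  \succeq \cdots \succeq \zeta_{m+1}$. We thus have a chain of primes
  \[
    \pp_0 \subseteq \pp_1 \subseteq \cdots \subseteq \pp_{m+1}.
  \]
  The ring $A^\circ/\pp_0$ is a $\tilde K$-subalgebra of $\tilde K(\zeta)$. The
  Krull dimension of a domain over a field is at most its transcendence degree,
  so $A^\circ/\pp_0$ has dimension at most $N$. Hence $\pp_j = \pp_{j+1}$ for
  some $j \le N$.

  Let $g \in A^\circ$, and choose $g' \in A^\circ$ as in \eqref{eq:pullback}.
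  For $n \le m$ we have $|g(\zeta_{n+1})| = |g'(\zeta_n)|$, and therefore
  \begin{equation}
    \label{eq:recursion}
    g \in \pp_{n+1} \iff g' \in \pp_n.
  \end{equation}
  So $\pp_{n-1} = \pp_n$ implies $\pp_n = \pp_{n+1}$ for $1 \le n \le m$. It
  follows that
  \[
    \pp_j = \pp_{j+1} = \cdots = \pp_{m+1}.
  \]
  Since $h \notin \pp_j$, we get $h \notin \pp_{m+1}$. That is,
  $|h(\zeta_{m+1})| = 1$. All of the assertions now follow by induction on $m$.
\end{proof}

The third lemma attaches a dynamical system over $\tilde K$ to a trapping
point. For a fixed point of type~II on the line, it is the usual tangent map.

\begin{lemma}[Third Trapping Lemma]
  \label{lem:third}
  Let $\zeta$ be trapping for the patch $(U,h)$, and let $h_n \in \tilde
  K(\zeta)^\times$ be the reduction of $h \circ f^n$. There are a finitely
  generated subextension $E$ of $\tilde K(\zeta)/\tilde K$ and a $\tilde
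  K$-algebra homomorphism $\psi^* \colon E \to E$ such that
  \[
    h_n \in E \quad \text{and} \quad h_{n+1} = \psi^*(h_n)
    \qquad \text{for all } n \ge N.
  \]
\end{lemma}

\begin{proof}
  Let $R \subset K(X)$ be the localization of $A^\circ$ at $\pp_N$, and let $E$
  be its residue field. The function $h$ is a unit of $R$, so
  \eqref{eq:pullback} shows that $g \circ f \in R$ for $g \in A^\circ$. By
  \eqref{eq:recursion} and the equality $\pp_{N+1} = \pp_N$, the element $g
  \circ f$ is a unit of $R$ exactly when $g \notin \pp_N$. Thus $r \mapsto r
  \circ f$ is a local endomorphism of $R$. It induces $\psi^* \colon E \to E$.

  Every $r \in R$ satisfies $|r(\zeta_N)| \le 1$, with equality exactly when
  $r$ is a unit. So the map that sends $r$ to the reduction of $r \circ f^N$ at
  $\zeta$ embeds $E$ in $\tilde K(\zeta)$. The latter field is finitely
  generated over $\tilde K$ by Lemma~\ref{lem:affinoid}, and hence so is $E$.
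  The embedding sends the class of $h \circ f^k \in R$ to $h_{N+k}$, which
  gives the displayed formulas.
\end{proof}


\section{Existence of trapping points}
\label{sec:existence}

For a finite set $\cE \subset K(X)$ and a point $y \in \Val(X)$, write
$K[\cE_y]$ for the $K$-algebra generated by
\[
  \cE_y = \{e \in \cE : |e(y)| \le 1\}.
\]
The next proposition contains all of the topology in the proof.

\begin{proposition}
  \label{prop:domination}
  Let $f$ be a surjective endomorphism of a unirational projective variety $X$,
  and let $\cE \subset K(X)$ be finite. There is a divisorial point $\zeta$
  such that
  \[
    |g(f(\zeta))| \le |g(\zeta)| \qquad \text{for all } g \in K[\cE_{f(\zeta)}].
  \]
\end{proposition}

\begin{proof}
  The embedding of $X$ and the functions in $\cE$ map the generic point of $X$
  to $\PP^M_\cO \times (\PP^1_\cO)^{\cE}$. Let $\cX$ be the closure of its
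  image, and choose $\cY \to \cX$ as in Theorem~\ref{thm:alteration}. We obtain
  a generically finite surjection $\pi \colon Y \to X$, and each $e \in \cE$
  defines a morphism $\cY \to \PP^1_\cO$. Let $\tau \colon Y^\an \to S$ be the
  retraction of Theorem~\ref{thm:skeleton}.

  \medskip
  \emph{Step 1. There is $y' \in Y^\an$ with}
  \begin{equation}
    \label{eq:coincidence}
    \pi(y') = f\big(\pi(\tau(y'))\big).
  \end{equation}
  Apply Lemma~\ref{lem:transfer} to $K(Y)/K(X)$, and then apply $\tau$ to each
  entry. This gives a continuous map
  \[
    \beta \colon \Val(X) \to \Sym^m S
  \]
  such that every entry of $\beta(x)$ has the form $\tau(y')$ with $\pi(y') =
  x$.

  Since $X$ is unirational, $K(\PP^N)$ is a finite extension of $K(X)$. Using
  Lemma~\ref{lem:transfer} again, and then restricting absolute values, we get
  continuous maps
  \[
    \Val(X) \to \Sym^{\ell} \Val(\PP^N) \to \Sym^{\ell} \Val(X)
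  \]
  whose composite sends $x$ to $(x,\ldots,x)$. The middle space is
  contractible, because $\Val(\PP^N)$ is. So this diagonal map is homotopic to
  a constant.

  Let $\Psi \colon S \to \Sym^{\ell m} S$ send $s$ to the tuple
  $\beta(f(\pi(s)))$ repeated $\ell$ times. It is continuous and factors
  through the diagonal map above, so it is homotopic to a constant. By
  Theorem~\ref{thm:maxwell}, some $s$ is an entry of $\beta(f(\pi(s)))$. Then
  $s = \tau(y')$ with $\pi(y') = f(\pi(s))$, which is \eqref{eq:coincidence}.

  \medskip
  \emph{Step 2. There is a solution of \eqref{eq:coincidence} for which
    $\tau(y')$ is divisorial.}
  Choose a building block $(\cU,\iota,t)$ such that $\iota(\cU_\eta)$ contains
  the point found in Step~1, and put $\rho = \pi \circ \iota \colon \cU_K \to
  X$. Let $\Sigma$ be the set of $u \in \RR^N$ for which there are $y,z \in
  \cU_\eta$ with
  \begin{equation}
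    \label{eq:pair}
    t(z) = \eta_u, \qquad \log|t_i(y)| = u_i \ \ (1 \le i \le N), \qquad
    \rho(y) = f(\rho(z)).
  \end{equation}
  By Step~1 and part~\ref{item:block} of Theorem~\ref{thm:skeleton}, the set
  $\Sigma$ is nonempty. Conversely, any solution of \eqref{eq:pair} has
  $\tau(\iota(y)) = \iota(z)$, so that $\iota(y)$ solves
  \eqref{eq:coincidence}. If $u \in \Gamma^N$, then $\eta_u$ is divisorial, and
  so is $\iota(z)$ because $t$ and $\iota$ are \'etale. It remains to show that
  $\Sigma$ meets $\Gamma^N$.

  Let $K'$ be an algebraically closed valued extension of $K$, with valuation
  ring $\cO'$. Consider the following condition on $c \in \Gm^N(K')$:
  \begin{quote}
    there are $a,b \in \cU(\cO')$ with $t(b) = c$, with $|t_i(a)| = |c_i|$ for
    all $i$, and with $\rho(a) = f(\rho(b))$.
  \end{quote}
  This is a first-order condition with parameters in $K$. Algebraically closed
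  nontrivially valued fields admit quantifier elimination \cite{Rob56}. So the
  condition is equivalent to a finite Boolean combination $\Theta$ of
  inequalities $|P(c)| \le |Q(c)|$, where $P$ and $Q$ are polynomials over $K$
  and $\Theta$ does not depend on $K'$.

  We claim that $u \in \Sigma$ if and only if $\eta_u$ satisfies $\Theta$.
  Given $y,z$ as in \eqref{eq:pair}, their completed residue fields both extend
  that of $\rho(y) = f(\rho(z))$. Embed them in a common algebraically closed
  valued extension of this field. The resulting points $a,b$ show that $\Theta$
  holds at $\eta_u$. Conversely, suppose that $\Theta$ holds at $\eta_u$. Let
  $K'$ be the completed algebraic closure of the completed residue field of
  $\eta_u$, and let $c$ be the tautological point. The images in $\cU_\eta$ of
  the points $a,b$ then solve \eqref{eq:pair}.

  By \eqref{eq:monomial}, the set $\Sigma$ is therefore a finite Boolean
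  combination of conditions $\langle \nu,u \rangle \le \gamma$ with $\nu \in
  \ZZ^N$ and $\gamma \in \Gamma$. It is a finite union of sets defined by
  linear equations and strict inequalities of this shape. Since $\Gamma$ is
  divisible and dense, the solutions in $\Gamma^N$ of such a system of
  equations are dense among its real solutions. Hence the nonempty set $\Sigma$
  meets $\Gamma^N$.

  \medskip
  \emph{Step 3. The inequality.}
  Take $y'$ as in Step~2, and put $\zeta = \pi(\tau(y'))$. This point is
  divisorial, and $f(\zeta) = \pi(y')$. Let $e \in \cE_{f(\zeta)}$. As $|e(y')|
  \le 1$, the morphism $e \colon \cY \to \PP^1_\cO$ sends the reduction of $y'$
  into $\Aff^1_\cO$. So $e$ lies in the local ring of $\cY$ at that reduction.
  Every $g \in K[\cE_{f(\zeta)}]$ is a scalar multiple of an element of this
  local ring. Part~\ref{item:order} of Theorem~\ref{thm:skeleton} now gives
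  \[
    |g(f(\zeta))| = |g(y')| \le |g(\tau(y'))| = |g(\zeta)|. \qedhere
  \]
\end{proof}

We cannot predict where $\zeta$ will lie, so we choose $\cE$ to cover all
possibilities at once. Here we use that $f$ is a morphism on a projective
variety.

\begin{proof}[Proof of Theorem~A]
  Fix $y \in X^\an$, and let $\xi_n \in X$ be the scheme-theoretic point under
  $f^n(y)$. Choose a hyperplane that contains none of $\xi_0,\ldots,\xi_N$, and
  let $U = \Spec A$ be its complement in $X$. The closed subset $U
  \smallsetminus f^{-1}(U)$ of $U$ contains none of $\xi_0,\ldots,\xi_{N-1}$.
  By prime avoidance, some $h \in A$ vanishes on this subset but at none of
  $\xi_0,\ldots,\xi_{N-1}$. Then $(U,h)$ is a patch.

  Consider a finite set of generators of $A$ together with the functions
  \[
    h \circ f^n \quad \text{and} \quad 1/(h \circ f^n), \qquad 0 \le n < N.
  \]
  All of these are regular at $\xi_0$, so they are bounded on an open
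  neighborhood of $y$ in $X^\an$. Multiply them by a small nonzero constant so
  that they are bounded by~1 there. By compactness, finitely many such
  neighborhoods cover $X^\an$. Let $\cE$ be the union of the corresponding sets
  of rescaled functions.

  Let $\zeta$ be the point given by Proposition~\ref{prop:domination}, and let
  $(U,h)$ be the patch of a neighborhood that contains $f(\zeta)$. The algebra
  $K[\cE_{f(\zeta)}]$ contains $A$, so $f(\zeta) \preceq \zeta$. For $0 \le n <
  N$, it also contains $h \circ f^n$ and its inverse, so
  \[
    |h(f^{n+1}(\zeta))| = |h(f^n(\zeta))|.
  \]
  The common value lies in $|K^\times|$ by Lemma~\ref{lem:affinoid}, and we
  rescale $h$ to make it~1. The Second Trapping Lemma shows that $\zeta$ is
  trapping and that its orbit decreases.

  For each $g \in A$, the sequence $|g(f^n(\zeta))|$ decreases to a limit.
  These limits define a multiplicative seminorm on $A$, and thus a point of
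  $U^\an$ to which the orbit converges. It is fixed because $f$ is continuous.
\end{proof}

\begin{remark}
  Unirationality was used only in Step~1, to find a finite extension $L$ of
  $K(X)$ with $\Val(L)$ contractible. By Theorem~\ref{thm:skeleton}, the
  function field of any smooth proper variety with good reduction would serve
  as $L$. Theorems~A and~B hold for every $X$ that admits such an extension.
\end{remark}


\section{Classical points beneath a trapping point}
\label{sec:classical}

Let $\zeta$ be trapping for the patch $(U,h)$. Its \textbf{trapped set} is
\[
  \Omega = \{x \in U^\an : x \preceq \zeta, \text{ and } f^n(x) \in U^\an
  \text{ with } |h(f^n(x))| = 1 \text{ for all } n \ge 0\}.
\]
The First Trapping Lemma gives the implication
\begin{equation}
  \label{eq:one_step}
  x \preceq \zeta \text{ and } |h(x)| = 1 \quad \Longrightarrow \quad
  f(x) \preceq f(\zeta) \preceq \zeta.
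\end{equation}
So $f(\Omega) \subset \Omega$. Each $g \in A$ is bounded by $|g(\zeta)|$ on
$\Omega$. The point $\zeta$ belongs to $\Omega$, and we must show that there
are classical points as well.

\begin{proposition}
  \label{prop:classical}
  The trapped set contains a neighborhood in $X^\an$ of a smooth classical
  point.
\end{proposition}

\begin{proof}
  Let $V \subset U^\an$ be as in Lemma~\ref{lem:affinoid}. The elements $h_n$
  of the Third Trapping Lemma are nonzero rational functions on $\tilde V$. We
  first find a closed point $v \in \tilde V$ at which every $h_n$ is regular
  and nonzero.

  Let $W$ be a variety over $\tilde K$ with function field $E$. The inclusion
  $E \subset \tilde K(\zeta)$ and the homomorphism $\psi^*$ define dominant
  rational maps
  \[
    q \colon \tilde V \dashrightarrow W \qquad \text{and} \qquad
    \psi \colon W \dashrightarrow W.
  \]
  Write $\bar h$ for $h_N$ regarded as a function on $W$. Then
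  \begin{equation}
    \label{eq:tail}
    h_{N+k} = \bar h \circ \psi^k \circ q \qquad (k \ge 0).
  \end{equation}
  Choose a dense open set $Z \subset \tilde V$ on which $q$ is regular and
  $h_0,\ldots,h_{N-1}$ are invertible. Choose a dense open set $W_0 \subset W$,
  contained in $q(Z)$, on which $\psi$ is regular and $\bar h$ is invertible.
  By Lemma~\ref{lem:orbit}, some $w \in W_0(\tilde K)$ has its forward orbit in
  $W_0$. In view of \eqref{eq:tail}, any closed point $v \in Z$ with $q(v) = w$
  has the required property.

  Put $V_0 = V$ and $V_{n+1} = \{x \in V_n : |h(f^n(x))| = 1\}$. We show by
  induction that $V_n$ is the preimage of a principal open neighborhood $\tilde
  V_n$ of $v$, and that $f^n(x) \preceq \zeta$ for all $x \in V_n$. For $n = 0$
  this holds because $\zeta$ is the Shilov boundary of $V$. Assume it holds for
  $n$. Then $h \circ f^n$ is an analytic function on the affinoid $V_n$,
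  bounded by~1. Its reduction is a regular function on $\tilde V_n$ that equals
  $h_n$ in $\tilde K(\zeta)$, so it does not vanish at $v$. The set $V_{n+1}$
  is the preimage of its nonvanishing locus. By \eqref{eq:one_step}, we have
  $f^{n+1}(x) \preceq \zeta$ for $x \in V_{n+1}$. This completes the induction.

  It follows that the preimage of $v$ in $V$ lies in $\Omega$. This preimage is
  open in $V$ and contains a classical point. Finally, $V$ lies in the smooth
  locus, and an affinoid domain is a neighborhood of each of its classical
  points.
\end{proof}

\begin{proof}[Proof of Theorem~B]
  By Theorem~A and Proposition~\ref{prop:classical}, a trapped set $\Omega$
  contains an affinoid domain $B$ that is isomorphic to the closed unit
  polydisk of dimension $N$. A linear change of coordinates on $\PP^M$ is
  bi-Lipschitz for the chordal metric, so we may assume that $U = X \cap
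  \Aff^M$. Let $x_1,\ldots,x_M$ be the affine coordinates.

  Since $f^n(B) \subset \Omega$, the analytic functions $x_i \circ f^n$ are
  bounded on $B$ by $|x_i(\zeta)|$ for all $n$. Their power series coefficients
  satisfy the same bound, so these functions are uniformly Lipschitz on $B(K)$.
  The chordal distance between two points of $K^M$ is at most the norm of their
  difference. Thus the open set $B(K)$ lies in $\cF(f)$, and its forward orbit
  is bounded in $K^M$. This orbit misses a neighborhood of the nonempty set
  $(X \smallsetminus U)(K)$, so $f$ is not topologically transitive.
\end{proof}

For the corollary, let $\xi$ be the Gauss point of $\PP^{N,\an}$ in any system
of linear coordinates. The equilibrium measure $\mu_f$ is the weak limit of the
probability measures $\mu_n = d^{-Nn}(f^n)^*\delta_\xi$, and $\mu_n$ is
supported on $f^{-n}(\xi)$. This is the construction of the measure from the
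canonical metric; see \cite{CL06} and \cite[\S3]{Gub10}.

\begin{proof}[Proof of Corollary~\ref{cor:support}]
  By Theorem~B, we may choose coordinates in which $\cO^N \subset \cF(f)$. Let
  $D$ be the closed Berkovich unit polydisk, which contains $\xi$. Suppose that
  an open set $O \subset \PP^{N,\an}$ meets the support of $\mu_f$. Then
  $\mu_n(O) > 0$ for some $n$, so $O$ meets $f^{-n}(D)$. As $f$ is finite,
  $f^{-n}(D)$ is strictly affinoid, and its classical points are dense in it.
  These points lie in $\cF(f)$. Hence $O$ meets $\cF(f)$.

  Now let $x \in \cF(f)$. There is a ball about $x$ whose image under each
  iterate has chordal diameter at most $1/2$. Its closure in $\PP^{N,\an}$ is a
  neighborhood of $x$. The closure of a chordal ball of radius $1/2$ does not
  contain $\xi$, so this neighborhood contains no iterated preimage of $\xi$.
  Thus $x$ is not in the support of $\mu_f$.
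\end{proof}


\section{Periodic polydisks}
\label{sec:polydisks}

Let $X = \PP^N$, let $\zeta$ be trapping for the patch $(U,h)$, and identify
$U$ with $\Aff^N$. The set $\Omega(K)$ of classical trapped points is a
nonempty, bounded, forward invariant subset of $K^N$. We begin by showing that
it is uniformly open.

\begin{lemma}
  \label{lem:uniform}
  There is $\delta \in |K^\times|$ such that $x + a \in \Omega(K)$ whenever $x
  \in \Omega(K)$ and $\|a\| \le \delta$.
\end{lemma}

\begin{proof}
  For classical points $x,x' \preceq \zeta$, write $x \sim x'$ if $|g(x) -
  g(x')| < 1$ for all $g \in A^\circ$. If $x \sim x'$ and $|h(x)| = 1$, then
  $|h(x')| = 1$. In this case $f(x) \sim f(x')$, by \eqref{eq:one_step} and
  because $g \circ f = g'/h^e$ with $g' \in A^\circ$. It follows that
  $\Omega(K)$ is a union of equivalence classes.

  Let $V$ be as in Lemma~\ref{lem:affinoid}. By the Gerritzen--Grauert theorem,
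  it is a finite union of rational domains in a polydisk
  \cite[\S7.3.5]{BGR84}. Each of these is stable under small translations. So
  there is $\delta_0 \in |K^\times|$ such that $V(K) + a \subset V(K)$ for
  $\|a\| \le \delta_0$. For such $a$ and any polynomial $g$, the polynomial $z
  \mapsto g(z+a)$ is bounded by $|g(\zeta)|$ on $V(K)$, and hence at $\zeta$.
  Therefore
  \[
    |g(x+a)| \le |g(\zeta)| \qquad \text{for all classical } x \preceq \zeta
    \text{ and } \|a\| \le \delta_0.
  \]
  In particular, $x + a \preceq \zeta$. For $g \in A^\circ$, the Cauchy
  estimates in the variable $a$ give $|g(x+a) - g(x)| \le \|a\|/\delta_0$. So
  $x + a \sim x$ when $\|a\| < \delta_0$, and any $\delta < \delta_0$ in
  $|K^\times|$ will do.
\end{proof}

Rescale the coordinates so that $\delta = 1$, and choose $C \ge 1$ with $\|x\|
\le C$ on $\Omega(K)$. Let $x \in \Omega(K)$. A convergent power series without
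zeros on a closed polydisk is invertible. By induction on $n$, each $f^n$ is
therefore given on $x + \cO^N$ by convergent power series. Their coefficients
are bounded by $C$. For $\|a\| \le 1$ we obtain
\begin{equation}
  \label{eq:cauchy}
  \begin{gathered}
    \|Df^n(x)\| \le C, \qquad \|f^n(x+a) - f^n(x)\| \le C\|a\|, \\
    \|Df^n(x+a) - Df^n(x)\| \le C\|a\|, \\
    \|f^n(x+a) - f^n(x) - Df^n(x)a\| \le C\|a\|^2.
  \end{gathered}
\end{equation}

The coefficients of $f$ need not lie in a locally compact subfield of $K$. The
next lemma recovers the compactness that we need.

\begin{lemma}
  \label{lem:compact}
  Suppose that $K$ is the completed algebraic closure of a local field $k$. For
  each $x \in \Omega(K)$, the set $\{(f^n(x), Df^n(x)) : n \ge 0\}$ has compact
  closure.
\end{lemma}

\begin{proof}
  Fix $0 < \varepsilon < 1$. On $\Aff^N$, the coordinates of $f$ are
  polynomials divided by a power of $h$. Approximate the coefficients of these
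  polynomials and of $h$ by elements algebraic over $k$. As $\Omega(K)$ is
  bounded and $|h| = 1$ there, we obtain a rational map $\varphi$ whose
  denominator has absolute value~1 on $\Omega(K)$ and which satisfies
  $\|\varphi - f\| \le \varepsilon$ on $\Omega(K)$. By Lemma~\ref{lem:uniform},
  it preserves $\Omega(K)$, and its iterates are also given by convergent power
  series on each unit ball in $\Omega(K)$.

  Let $y \in \Omega(K)$ and $y_i = \varphi^i(y)$. Then
  \[
    f^n(y) - \varphi^n(y) = \sum_{i=0}^{n-1}
    \Big( f^{n-i-1}\big(f(y_i)\big) - f^{n-i-1}\big(\varphi(y_i)\big) \Big).
  \]
  Each term has norm at most $C\varepsilon$ by \eqref{eq:cauchy}. So $\|f^n -
  \varphi^n\| \le C\varepsilon$ on $\Omega(K)$ for all $n$. The Cauchy
  estimates give the same bound for $\|Df^n - D\varphi^n\|$.

  Choose $x'$ algebraic over $k$ with $\|x - x'\| \le \varepsilon$. By the
  preceding bounds and \eqref{eq:cauchy}, the pair $(f^n(x),Df^n(x))$ is within
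  $C\varepsilon$ of $(\varphi^n(x'), D\varphi^n(x'))$. The latter pairs are
  bounded and have entries in a single finite extension of $k$, so they form a
  totally bounded set. Since $\varepsilon$ is arbitrary, the set in the lemma
  is totally bounded. Its closure is compact because $K$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem~C]
  The set $\Omega(K)$ is closed, being a union of unit balls. By
  Lemma~\ref{lem:compact}, it contains a nonempty compact forward invariant
  set, and hence a recurrent point $x$. Using the lemma again, choose integers
  $n_i \ge 1$ and a matrix $J$ such that
  \[
    f^{n_i}(x) \to x \qquad \text{and} \qquad Df^{n_i}(x) \to J.
  \]
  For fixed $j \ge 1$, the estimates \eqref{eq:cauchy} and the chain rule give
  $f^{jn_i}(x) \to x$ and $Df^{jn_i}(x) \to J^j$. So $\|J^j\| \le C$ for all
  $j$. In particular, the characteristic polynomial of $J$ has coefficients in
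  $\cO$. By the Cayley--Hamilton theorem, the module
  \[
    \Lambda = \cO^N + J\cO^N + \cdots + J^{N-1}\cO^N
  \]
  is stable under $J$. It is finitely generated, so it is free of rank $N$. It
  contains $\cO^N$, and its elements have norm at most $C$.

  Choose $c \in K^\times$ with $|c| \le C^{-3}$. Then choose $n$ among the
  $n_i$ so that $\|f^n(x) - x\| \le |c|$ and $\|Df^n(x) - J\| \le C^{-1}$. If
  $a \in c\Lambda$, then $\|a\| \le C|c| \le 1$, and \eqref{eq:cauchy} gives
  \[
    \|f^n(x+a) - x - Ja\|
    \le \max\big(|c|,\ C^{-1}\|a\|,\ C\|a\|^2\big) \le |c|.
  \]
  Thus $f^n(x+a) \in x + Ja + c\,\cO^N \subset x + c\Lambda$. The iterate $f^n$
  maps $x + c\Lambda$ into itself, and an affine change of coordinates $\gamma$
  carries this set to $\cO^N$.
\end{proof}

In dimension one, a periodic polydisk can always be centered at a classical
fixed point. Our last example shows that this fails in dimension two.

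\begin{example}[No nonrepelling fixed point]
  \label{ex:saddle_node}
  Fix $t \in K$ with $0 < |t| < 1$. Consider the quadratic maps of $K^3$ given
  by
  \[
    G(x,y,z) = (xz + y^2,\ -x^2,\ xy) \qquad \text{and} \qquad
    F(x,y,z) = G(x,y,z) + tz \cdot (x,y,z).
  \]
  The vector field $G$ defines the quadratic foliation with a single
  singularity, of saddle-node type, from the classification in \cite{CDGM10}.

  A nonzero vector $P = (x,y,z)$ has $F(P) \in K \cdot P$ if and only if $G(P)
  \in K \cdot P$. Two of the minors that express this condition are
  \[
    x(xz + y^2) = 0 \qquad \text{and} \qquad y(xz+y^2) + x^3 = 0.
  \]
  They force $x = y = 0$, and $F(0,0,1) = (0,0,t)$. So $F$ has no nontrivial
  zero, and
  \[
    f = [\,(1+t)xz + y^2 : tyz - x^2 : xy + tz^2\,]
  \]
  is an endomorphism of $\PP^2$ whose only classical fixed point is $[0:0:1]$.
  In the chart $z = 1$, we have
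  \[
    f(x,y) = \left( \frac{(1+t)x + y^2}{t + xy},\ \frac{ty - x^2}{t + xy} \right).
  \]
  The multipliers at the fixed point are $1$ and $1 + t^{-1}$. The second has
  absolute value greater than~1, so the derivatives of the iterates at this
  point are unbounded. By the Cauchy estimates, it lies in the Julia set.

  A trapping point is nevertheless easy to see here. The reduction of $f$ is
  the birational map defined by $G$, so the Gauss point is fixed. There is also
  a nonrepelling cycle $[1:0:0] \leftrightarrow [0:1:0]$ of period two, along
  which the reduction is regular.
\end{example}


\end{document}
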